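\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25truemm]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sep}{\mathrm{sep}}
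\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}

\title{\bf An embedding problem for finite torsors\\ over the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic $p>0$. We prove that a finite $k$-group scheme is a quotient of the Nori fundamental group scheme of $\A^1_k$ if and only if it has no nontrivial linearly reductive quotient. For constant groups this is Raynaud's theorem, which we use. For local group schemes it is Otabe's purely inseparable Abhyankar conjecture for the affine line. We obtain it by removing the solvability assumption from Otabe's embedding theorem over $\A^1_k$. No classification of simple Lie algebras is used.
\end{abstract}

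\section{Introduction}

\subsection{The Abhyankar conjecture and its purely inseparable analogue}

Let $k$ be an algebraically closed field of characteristic $p>0$. The group of a connected \'etale Galois cover of $\A^1_k$ is \textit{quasi-$p$}, that is, it has no nontrivial quotient of order prime to $p$. Abhyankar \cite{ab57} predicted that there is no other restriction. Serre \cite{se90} treated solvable groups by means of embedding problems, and Raynaud settled the general case.

\begin{thm}(Raynaud, cf.~\cite{ra94})\label{thm:raynaud}
Every finite quasi-$p$-group is a quotient of $\pi_1^{\text{\'et}}(\A^1_k)$.
\end{thm}

Harbater \cite{ha94} and Pop \cite{pop} extended this to all affine curves.

The same problem can be posed for Nori's fundamental group scheme $\pi^{\N}$ \cite{no82}, which classifies torsors under all finite group schemes. Let $X$ be a smooth projective connected curve of $p$-rank $\gamma$, and let $x_0,\dots,x_{n-1}$ be $n\ge1$ distinct points. Put $U=X\setminus\{x_0,\dots,x_{n-1}\}$, $X_0=X\setminus\{x_0\}$ and $\mathbf D=(x_i)_{i=1}^{n-1}$. If a finite local group scheme $G$ is a quotient of $\pi^{\N}(U)$, then its character group $\X(G)$ embeds in $(\Q_p/\Z_p)^{\oplus\gamma+n-1}$ \cite[Proposition 3.1]{ot18}.

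\begin{ques}(Otabe, cf.~\cite[Question 3.3]{ot18})\label{ques}
Is this necessary condition also sufficient?
\end{ques}

Otabe answered the question for nilpotent group schemes and for Frobenius kernels of simply connected semisimple groups \cite{ot18}. He then proved the following embedding theorem, in which root stacks control the ramification at $x_1,\dots,x_{n-1}$.

\begin{thm}(Otabe, cf.~\cite[Theorem 1.8]{ot19})\label{thm:otabe}
Let $1\to G'\to G\to G''\to1$ be an exact sequence of finite local $k$-group schemes such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\X(G)$ embeds in $(\Q_p/\Z_p)^{\oplus\gamma+n-1}$,
\item $G''$ is a quotient of $\varprojlim_{\mathbf r}\pi^{\N}(\sqrt[p^{\mathbf r}]{\mathbf D/X_0})$,
\item $G'$ is solvable.
\end{enumerate}
Then, for some $\mathbf r$, the root stack $\sqrt[p^{\mathbf r}]{\mathbf D/X_0}$ carries a Nori-reduced $G$-torsor whose total space is a scheme.
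\end{thm}

For $U=\A^1_k$, the positive answer to Question \ref{ques} is stated as a conjecture by Otabe, Tonini and Zhang \cite[Conjecture 1.3]{otz}. They prove it for non-abelian simple group schemes when $p>5$, using the classification of simple Lie algebras. That classification does not cover $p=2,3$.

\subsection{Main theorem}

Over the affine line we remove condition (iii) from Theorem \ref{thm:otabe}. We also allow $G$ to be disconnected.

\begin{thm}(cf.~\S\ref{subsec:proof})\label{thm:main}
Let $1\to G'\to G\to G''\to1$ be an exact sequence of finite $k$-group schemes with $G'$ local. Assume that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\Hom(G,\mu_p)=0$,
\item $P''$ is a Nori-reduced $G''$-torsor over $\A^1_k$.
\end{enumerate}
Then there are a finite generically \'etale map $f:\A^1_k\to\A^1_k$ and a Nori-reduced $G$-torsor $P$ over $\A^1_k$ such that $P/G'\simeq f^*P''$.
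\end{thm}

Together with Theorem \ref{thm:raynaud}, this determines all finite quotients of $\pi^{\N}(\A^1_k)$.

\begin{cor}\label{cor:line}
For a finite $k$-group scheme $G$, the following are equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $G$ is a quotient of $\pi^{\N}(\A^1_k)$.
\item $G(k)$ is quasi-$p$ and $\Hom(G,\mu_p)=0$.
\item $G$ has no nontrivial linearly reductive quotient.
\end{enumerate}
In particular, in every characteristic, a finite local group scheme $G$ of any height is a quotient of $\pi^{\N}(\A^1_k)$ if and only if $\X(G)=0$.
\end{cor}

Over an arbitrary curve we obtain the following.

\begin{cor}\label{cor:curves}~
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If a finite group scheme $G$ has no nontrivial linearly reductive quotient, then $U$ carries a Nori-reduced $G$-torsor which extends to $X_0$.
\item Let $G$ be a finite local group scheme such that $\X(G)$ embeds in $(\Q_p/\Z_p)^{\oplus\gamma+n-1}$. Suppose that $\X(G/G')=0$ for some solvable normal subgroup $G'$. Then the conclusion of Theorem \ref{thm:otabe} holds for $G$.
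\end{enumerate}
\end{cor}

\begin{rem}
Question \ref{ques} is thus settled whenever $\gamma+n-1=0$. If $\gamma+n-1>0$, we do not settle it for those $G$ whose quotient by the largest solvable normal subgroup has a nontrivial character. Our method uses separable self-maps of $\A^1_k$ close to the Frobenius, and a general curve has no such maps. Nor do we claim that $f$ can be taken to be the identity in Theorem \ref{thm:main}.
\end{rem}

As in \cite{se90} and \cite{ot19}, we reduce to a minimal normal kernel. The main case is that of a non-commutative kernel. Liftings of $P''$ then come from connections with zero $p$-curvature. We pull the problem back along $t\mapsto t^p+st$. At $s=0$ there is an obvious solution, and it deforms formally in $s$. The difficulty is to keep the pole order at infinity bounded. We do this by twisting along a single horizontal root vector at infinity whose direction is irrational.

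The use of Frobenius to create room for deformation goes back to Mori \cite{mo79}. The matching of a local solution with a global one is in the spirit of formal patching \cite{ha94}. The way we clear denominators resembles Gromov's localization of sprays \cite{gr89}.

The paper is arranged as follows. In \S\ref{sec:conn} we translate the lifting problem into the language of connections. In \S\ref{sec:def} we prove the deformation result. In \S\ref{sec:EP} we treat the three kinds of minimal kernel and deduce the results above.

\section*{Notation}

Subgroups are closed subgroup schemes, and $G^0$ is the identity component of $G$. Groups act on torsors from the right. A $G$-torsor is \textit{Nori-reduced} if it has no reduction to a proper subgroup. A smooth connected curve $Y$ carries such a torsor if and only if $G$ is a quotient of $\pi^{\N}(Y)$. We use the equivalence between group schemes of height one and restricted Lie algebras \cite[II, \S7]{dg70}.

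Let $B$ be a ring of polynomials or Laurent series in one variable, with derivative $\partial$. A \textit{connection} on a finite free $B$-module is an additive map $D$ with $D(bv)=\partial(b)v+bDv$. It is \textit{$p$-flat} if $D^p=0$. An endomorphism is \textit{horizontal} if it commutes with $D$. If the $\zeta_i$ are commuting horizontal endomorphisms and $b_i\in B$, Jacobson's formula gives
\begin{equation}\tag{J}\label{eq:J}
\Bigl(D+\sum_i b_i\zeta_i\Bigr)^p=D^p+\sum_i\bigl(b_i^p\zeta_i^p+\partial^{p-1}(b_i)\zeta_i\bigr).
\end{equation}

\section{Liftings of torsors and connections}\label{sec:conn}

\subsection{Base change of Nori-reduced torsors}

\begin{lem}\label{lem:descent}
Let $f:Y'\to Y$ be a finite generically \'etale map of smooth connected curves, and let $P$ be a $G$-torsor over $Y$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If $HG^0=G$, then $P$ has at most one reduction to $H$, and any reduction of $f^*P$ to $H$ comes from one of $P$.
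\item If $P$ is Nori-reduced and $f^*(P/G^0)$ is connected, then $f^*P$ is Nori-reduced.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $P/H\to Y$ is a finite universal homeomorphism, so it has at most one section. A $Y$-morphism $Y'\to P/H$ factors through the integral curve $(P/H)_{\rm red}$. The function field of this curve is then both separable and purely inseparable over $k(Y)$. Hence $(P/H)_{\rm red}=Y$.

(2) If $f^*P$ reduces to $H$, connectedness gives $HG^0=G$, and (1) applies.
\end{proof}

\begin{lem}\label{lem:pullback}
Let $P$ be a Nori-reduced $G$-torsor over $\A^1_k$. Then $f^*P$ is Nori-reduced in each of the following cases.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item $f:X_0\to\A^1_k$ is finite of degree prime to $p$.
\item $f(t)=(t^p+st)^m$, where $s\in k^\times$ and $m>1$ is prime to $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The Galois cover $V=P/G^0$ is connected, and we must show that $f^*V$ is connected. In case (1), a common subcover of $V$ and $X_0$ is \'etale over $\A^1_k$ and tame at infinity, hence trivial.

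In case (2), let $V_m$ be the pullback of $V$ by $x\mapsto x^m$. It is connected by (1). Each of its Galois subcovers of degree $p$ comes from $V$, so it has an equation $z^p-z=g(x^m)$ with $\deg g$ prime to $p$. Such a curve has genus $(p-1)(m\deg g-1)/2>0$. Thus the Galois cover $x=t^p+st$, which has degree $p$ and genus $0$, is linearly disjoint from $V_m$.
\end{proof}

\subsection{Admissible connections}

Let $1\to N\to G\to G''\to1$ be exact, with $N$ of height one. Let $P''$ be a $G''$-torsor over $Y=\Spec k[x^p]$, and put $Y'=\Spec k[x]$.

Suppose that $Q=\Spec\cV$ is a $G$-torsor over $Y'$ with an identification $Q/N=P''\times_YY'$. A $G$-equivariant derivation of $\cV$ is an \textit{admissible connection} if it induces $1\otimes d/dx$ on $\cV^N=\cO(P'')\otimes_{k[x^p]}k[x]$. A pair $(Q,D_0)$ with $D_0$ admissible will be called a \textit{model}.

Let $\fn$ be the module of $G$-equivariant $\cV^N$-linear derivations of $\cV$. It is the twist of $\Lie N$ by $Q$. In particular, it is a restricted Lie subalgebra and a direct summand of $\End_{k[x]}(\cV)$. The admissible connections are the $D_0+A$ with $A\in\fn$, and
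\begin{equation}\label{eq:algebroid}
[D_0,\fn]\subseteq\fn,\qquad D_0^p\in\fn .
\end{equation}

\begin{lem}\label{lem:model}
A model exists. For any model, a $p$-flat admissible connection $D$ defines a $G$-torsor $P_D=\Spec\cV^D$ over $Y$, with $P_D/N=P''$ and $P_D\times_YY'=Q$.
\end{lem}

\begin{proof}
The Frobenius $G\to G^{(1)}$ factors through $G''$. Since $Y=Y'^{(1)}$, we can define $Q$ by $Q^{(1)}=P''\wedge^{G''}G^{(1)}$. For any $G$-torsor $P$ over an \'etale $Y$-scheme, the relative Frobenius of $P$ gives an isomorphism
\[
P\wedge^GG^{(1)}\simeq(P\times_YY')^{(1)},
\]
functorial in $(G,P)$. This identifies $Q/N$ with $P''\times_YY'$. It also identifies the pullback to $Y'$ of any local lifting of $P''$ with $Q$, compatibly with the quotients by $N$. So each local lifting gives a local admissible connection.

The stack of liftings of $P''$ is fppf locally the classifying stack of $N$. It is therefore smooth and surjective over $Y$, and has sections \'etale locally. Thus the admissible connections form a torsor under the coherent sheaf $\fn$ on the affine scheme $Y'$, and a global one exists.

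The last assertion follows from Cartier descent \cite[Theorem 5.1]{ka70}, which says that $\cV^D\otimes_{k[x^p]}k[x]=\cV$.
\end{proof}

A substitution $x=\phi(t)$ induces a map $\Spec k[t^p]\to Y$, given by the polynomial whose coefficients are the $p$th powers of those of $\phi$. We write $\phi^*$ for pullback along either map. Then $(\phi^*Q,\phi^*D_0)$ is a model for $\phi^*P''$, where
\[
(\phi^*D_0)(v\otimes b)=D_0v\otimes\phi'b+v\otimes b',\qquad(\phi^*D_0)^p=\phi'^{\,p}D_0^p .
\]

\subsection{A criterion for Nori-reducedness}

Fix a model and a $k[x]$-basis $\xi_1,\dots,\xi_d$ of $\fn$.

\begin{lem}\label{lem:proper}
Let $\phi\in t^mk[t]$ with $\phi'\neq0$, and suppose that $\phi^*P''$ is Nori-reduced. Let $A=\sum_{i,j}A_{ij}t^j\xi_i$, with $A_{ij}\in k$, be such that $D=\phi^*D_0+A$ is $p$-flat. If the vectors $(A_{1j},\dots,A_{dj})$ with $0\le j\le m-2$ span $k^d$, then $P_D$ is Nori-reduced.
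\end{lem}

\begin{proof}
Suppose that $P_D$ reduces to $H$. Then $HN=G$. By Lemma \ref{lem:descent}(1), the induced reduction of $\phi^*Q$ comes from an equivariant map $\rho:Q\to H\backslash G$. For $v\in\rho^*\cO(H\backslash G)$, the element $v\otimes1$ is a function on $P_D$. Hence $\phi'D_0v+Av=0$. Modulo $t^{m-1}$ this reads
\[
\sum_{j\le m-2}t^j\sum_iA_{ij}(\xi_iv)|_{x=0}=0 .
\]
So $(\xi_iv)|_{x=0}=0$ for all $i$ and $v$. Identify the fiber of $Q$ at $x=0$ with $G$ by means of a point of the reduction. We find that the differential of $G\to H\backslash G$ kills $\Lie N$, that is, $\Lie N\subseteq\Lie H$. As $N$ has height one, $N\subseteq H$. Thus $H=G$.
\end{proof}

\section{Deformations of the Frobenius}\label{sec:def}

\subsection{An equation in the Cartier operator}

Let $\Lambda$ be a perfect $k$-algebra. Put $S=\Lambda((w))=\Lambda[[w]][1/w]$, $t=1/w$ and $\partial=d/dt$. Define $C:S\to S$ by $C(\sum_{j=0}^{p-1}t^jc_j^p)=c_{p-1}$. Then $C(a^pb)=aC(b)$ and $\partial^{p-1}b=-C(b)^p$.

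For an endomorphism $e$ of a free module of rank $r$, with eigenvalues $\lambda_1,\dots,\lambda_r$, put
\[
f_e(\tau)=\prod_{c\in\F_p^r}\Bigl(\tau-\sum_jc_j\lambda_j\Bigr)=\sum_{i=0}^ra_i(e)\tau^{p^i}.
\]
The $a_i(e)$ are universal polynomials in the coefficients of the characteristic polynomial. We have $a_r=1$ and $f_e(e)=0$. If $e$ is horizontal for a connection on $S^r$, then $\partial a_i(e)=0$, so $a_i(e)=\alpha_i^p$ with $\alpha_i\in S$. In this case we put
\[
L(c)=\sum_{i=0}^rC^i(\alpha_ic).
\]

\begin{lem}\label{lem:L}
Let $e$ be horizontal for $D$. Suppose that $D^p=\sum_{i<r}\eta_i^pe^{p^i}$ and $L(c)=\sum_{i<r}C^i\eta_i$. Define
\[
b_{r-1}=c,\qquad b_{i-1}=Cb_i+\alpha_ic-\eta_i\quad(0\le i<r).
\]
Then $D+\sum_{i=0}^{r-1}b_ie^{p^i}$ is $p$-flat.
\end{lem}

\begin{proof}
The recursion gives $b_{-1}=L(c)-\sum C^i\eta_i=0$. By \eqref{eq:J} and $f_e(e)=0$, the $p$th power of the new connection is $\sum_{i<r}(\eta_i+b_{i-1}-Cb_i-\alpha_ic)^pe^{p^i}=0$.
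\end{proof}

\begin{lem}\label{lem:localflat}
If $\Lambda=k$, then any connection $D$ on $S^r$ becomes $p$-flat after adding an $S$-linear combination of the operators $D^{p^i}$, $i\ge1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:L} with $e=D^p$, it suffices to show that $L$ is surjective. Let $i_0$ be the least index with $\alpha_{i_0}\ne0$, and let $q=p^{r-i_0}$. Since $C$ is surjective, it is enough to solve $\sum_{i\ge i_0}C^{i-i_0}(\alpha_ic)=\eta$ for any $\eta$. Substituting $c=\sum_{j<q}t^jc_j^q$ gives a polynomial equation of degree $q$ in $q$ variables. Its leading form $\alpha_{i_0}\sum t^jc_j^q$ has no nontrivial zero. The field $k((w))$ is $C_1$ \cite{la52}, so the homogenized equation has a nontrivial zero, and this zero is not at infinity.
\end{proof}

For deformations we need solutions of $L(c)=\eta$ which depend polynomially on $\eta$. Suppose that $\alpha_i=0$ for $i<i_0$. Let $S_l$ be $S$ with the module structure $a\cdot c=a^{p^l}c$. It is free with basis $t^j$, $0\le j<p^l$. For $n\ge r$, consider the $S$-linear map
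\[
\cL_n:\bigoplus_{l=r}^nS_l\longrightarrow\bigoplus_{m=0}^{n-i_0}S_m,\qquad
(c_l)\longmapsto\Bigl(\sum_{i=i_0}^rC^i(\alpha_ic_{m+i})\Bigr)_m,
\]
where $c_l=0$ for $l\notin[r,n]$. The sum of the components of $\cL_n(c_l)$ is $L(\sum c_l)$. Let $\Delta$ be a multiple of a minor of $\cL_n$ whose size is the rank of the target. Then $(\Delta,0,\dots,0)=\cL_n(\theta_l)$ for some $\theta_l\in S$. By linearity,
\begin{equation}\label{eq:inverse}
L\Bigl(\sum_{l=r}^n\theta_l\eta^{p^l}\Bigr)=\Delta\eta\qquad\text{for all }\eta\in S.
\end{equation}

\begin{lem}\label{lem:surj}
Suppose that $\Lambda$ is a perfect field, that $\alpha_{i_0}\neq0$, and that $\sum\alpha_i\tau^{p^i}$ has no nonzero root in $S^{\sep}$. Then $\cL_n$ is surjective for some $n$.
\end{lem}

\begin{proof}
The pairing $(z,c)\mapsto C^m(zc)$ identifies $S_m$ with its dual. We have $C^m(zC^i(\alpha c))=C^{m+i}(z^{p^i}\alpha c)$. So the kernel $\cK_n$ of the transpose of $\cL_n$ consists of the sequences $(z_0,\dots,z_{n-i_0})$ such that
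\begin{equation}\label{eq:rec}
\sum_{i=i_0}^r\alpha_iz_{l-i}^{p^i}=0
\end{equation}
for $r\le l\le n$. The truncations $\cK_{n+1}\to\cK_n$ are injective because $\alpha_{i_0}\ne0$.

Suppose that no $\cK_n$ vanishes. Then the infinite sequences satisfying \eqref{eq:rec} for all $l\ge r$ form a nonzero finite dimensional $S$-vector space $\cK$. The shift $(z_m)\mapsto(z_{m+1})$ is a $p$-linear endomorphism of $\cK$, and it is injective because $\alpha_r=1$. A $p$-linear endomorphism which is not nilpotent has a nonzero fixed vector over $S^{\sep}$. Since $S_m\otimes_SS^{\sep}=(S^{\sep})_m$, such a vector is a nonzero constant sequence in $S^{\sep}$ satisfying \eqref{eq:rec}. This contradicts the hypothesis.
\end{proof}

\subsection{Good triples and global connections}

Fix a model $(Q,D_0)$ and a basis $\xi_1,\dots,\xi_d$ of $\fn$, and let $r$ be the rank of $\cV$. Put $K=k(x)$ and $F=k((1/x))$. Let $Z$ be the affine $K$-scheme of pairs $(h,e)$ in $\fn_K$ with
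\[
h^p=h,\qquad[h,e]=e.
\]
If $h^p=h$, the operator $\varepsilon_h=-\sum_{i=1}^{p-1}(\ad h)^i$ is a projection onto the solutions of $[h,e]=e$. The scheme $Z$ is smooth. Indeed, if $(h',e')$ is any lift of a point of $Z$ across a square-zero ideal, then $(h'^p,\varepsilon_{h'^p}e')$ is a lift lying in $Z$.

\begin{definition}\label{def:good}
A \textit{good triple} consists of a $p$-flat connection $D\in D_0+\fn_F$ and a point $(h,e)\in Z(F)$, with $h$ and $e$ horizontal for $D$, such that the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item No nonzero $K$-linear form on $\fn_K$ vanishes on all the $e^{p^i}$, $i\ge0$.
\item If $a_i(e)=0$, then $a_i$ vanishes on the connected component of $Z$ containing $(h,e)$.
\item No nonzero root of $f_e$ lies in $(F^{\sep})^p$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:key}
Suppose that a good triple exists. Then there are $s\in k^\times$ and a polynomial $A=\sum_{i,j}A_{ij}t^j\xi_i$, with $A_{ij}\in k$, such that $(t^p+st)^*D_0+A$ is $p$-flat and $A_{i,(l-1)p}=s\delta_{il}$ for $1\le i,l\le d$.
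\end{prop}

\begin{proof}
Let $(D_0+A_\infty,h,e)$ be a good triple and let $\pi$ be an indeterminate. For any $k[\pi]$-algebra $\Lambda$, make $S=\Lambda((w))$ an $F$-algebra by
\[
x\longmapsto t^p+\pi t,\qquad 1/x\longmapsto w^p(1+\pi w^{p-1})^{-1}.
\]
Let $\nabla$ be the pullback of $D_0$. The connection $\nabla+\pi A_\infty$ is $p$-flat, and $h,e$ are horizontal for it. For $A\in\fn_S$ put $\psi(A)=(\nabla+A)^p$. By \eqref{eq:algebroid} this lies in $\fn_S$, and it is a polynomial in $t$ if $A$ is.

Let $\partial$ act on $\fn_S$ through the coordinates in the basis $\xi_i$. Then $\ad\nabla\equiv\partial\pmod\pi$. By Jacobson's formula, if $A,A'\in\pi\fn_S$ are congruent modulo $\pi^j$ with $j\ge1$, then
\begin{equation}\label{eq:lin}
\psi(A)-\psi(A')\equiv\partial^{p-1}(A-A')\pmod{\pi^{j+1}}.
\end{equation}

Call a monomial $t^j\xi_i$ \textit{free} if $j<pd$ and $j\not\equiv-1\pmod p$. Free monomials are killed by $\partial^{p-1}$. Let $\cT_\Lambda\subset\fn_S$ consist of the series in free monomials, and let $T:\fn_S\to\cT_\Lambda$ discard all other terms. Put $I=\sum_it^{(i-1)p}\xi_i$. We look for a polynomial solution of
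\begin{equation}\label{eq:goal}
\psi(A)=0,\qquad TA=\pi I
\end{equation}
over $\Lambda=k$, with $\pi$ mapping to a nonzero element $s$.

\medskip\noindent\textit{Step 1. Small perturbations at infinity.}
For a large integer $M$, let $\cY_\Lambda\subset\cT_\Lambda$ consist of the series which involve only exponents $j\le-M$. For $y\in\cY_\Lambda$ put $\psi_y=\psi(\pi A_\infty+y)$ and
\[
D_y=\nabla+\pi A_\infty+y+\sum_{j\ge0}t^{p^{j+1}-1}\psi_y^{p^j}.
\]
For large $M$ the series converges $w$-adically. The sum in \eqref{eq:J} telescopes, so $D_y$ is $p$-flat. Hence the operator $\Pi_y=\sum_{i<p}(-t)^i(\ad D_y)^i/i!$ maps $\fn_S$ to elements horizontal for $D_y$. Put
\[
h_y=\lim_{j\to\infty}(\Pi_yh)^{p^j},\qquad e_y=\varepsilon_{h_y}\Pi_ye .
\]
The limit exists for large $M$, because the successive differences are the $p^j$th powers of the $w$-adically small element $(\Pi_yh)^p-\Pi_yh$. Thus $(h_y,e_y)$ is a point of $Z(S)$, horizontal for $D_y$, and $(h_0,e_0)=(h,e)$.

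These constructions commute with change of $\Lambda$, so they respect congruences modulo $\pi^j$. As $M\to\infty$, the pair $(h_y,e_y)$ tends $w$-adically to $(h,e)$, uniformly in $\Lambda$ and $y$. In particular, for large $M$, the idempotent defining the component of $(h,e)$ in $Z$ takes the value $1$ at $(h_y,e_y)$. Let $i_0$ be the least index with $a_{i_0}(e)\ne0$. By (b), we have $a_i(e_y)=0$ for $i<i_0$.

\medskip\noindent\textit{Step 2. Removing a highly divisible $p$-curvature.}
First take for $\Lambda$ the perfect closure of $k(\pi)$, and $y=0$. We have $F^{1/p}=F(x^{1/p})$, and $x\notin S^p$ because $\partial x=\pi$. So $S/F$ is separable, and by (c) the hypothesis of Lemma \ref{lem:surj} holds. Fix $n$ and a nonzero minor of $\cL_n$ whose size is the rank of the target.

For perfect $\Lambda$ and any $y$, let $\Delta_y$ be the $p^{n+1}$th power of the same minor, formed with $e_y$. The $p^{n+1}$th power of an entry of $\cL_n$ is a series whose coefficients are powers of coefficients of some $a_i(e_y)$. Hence $\Delta_y$ makes sense for every $\Lambda$, commutes with change of $\Lambda$, and tends $w$-adically to $\Delta_0$ as $M\to\infty$, uniformly in $\Lambda$ and $y$. Choose a nonzero coefficient of $\Delta_0\in k[\pi]((w))$, and let $\nu-1$ be its $\pi$-adic order. We now fix $M$ so large that this coefficient is the same for all $\Delta_y$.

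We claim the following for perfect $\Lambda$.
\begin{quote}
$(*)$ Suppose that $e_y$ is horizontal for a connection $D'$, and that $D'^p=\sum_{i<r}\eta_i^pe_y^{p^i}$ with $\eta_i\in(\pi^{\nu+1}\Delta_y)^{p^r}S$. Then $D'$ becomes $p$-flat after adding an element of $\pi^{\nu+1}\fn_S$.
\end{quote}
Indeed, $\sum C^i\eta_i=\Delta_y\eta$ with $\eta\in\pi^{\nu+1}S$. By \eqref{eq:inverse} this equals $L(c)$ for some $c\in\pi^{(\nu+1)p^r}S$. By descending induction, the elements $b_i$ of Lemma \ref{lem:L} lie in $\pi^{(\nu+1)p^{i+1}}S$.

\medskip\noindent\textit{Step 3. The linearized problem.}
Let $\mathfrak a\subseteq\fn_F=F^d$ be the span of the $e^{p^i}$ with $i<r$. It contains $e^{p^i}$ for every $i$. We claim that
\begin{equation}\label{eq:dense}
F^d=\mathfrak a+x^dk[x]^d+x^{-M}k[[1/x]]^d .
\end{equation}
A $k$-linear form which kills the last two summands sends $v$ to the constant term of $\lambda(v)$, for some linear form $\lambda$ with coefficients in $k[x,1/x]$. If it also kills the $F$-subspace $\mathfrak a$, then $\lambda(\mathfrak a)=0$. By (a) we get $\lambda=0$, which proves \eqref{eq:dense}.

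Let $\bar e$ be $e$ modulo $\pi$, that is, $e$ with $t^p$ substituted for $x$. Make this substitution in \eqref{eq:dense}, and multiply by $t^j$ for $0\le j\le p-2$. We see that $b\mapsto T(\sum_{i<r}b_i\bar e^{p^i})$ maps
\[
\{b\in k((w))^r:\partial^{p-1}b=0\}
\]
onto the finite dimensional space $\cT_k/\cY_k$. Choose a subspace $\cB$ which maps isomorphically. Then, for every $\Lambda$, the map
\[
\ell:\cY_\Lambda\oplus(\cB\otimes_k\Lambda)\longrightarrow\cT_\Lambda,\qquad
(y,b)\longmapsto y+T\Bigl(\sum_{i<r}b_i\bar e^{p^i}\Bigr)
\]
is bijective.

\medskip\noindent\textit{Step 4. An approximate solution.}
Fix $J$ with $p^{J-1-r}\ge2\nu$. For $y\in\cY_\Lambda$ and $b\in S^r$ with $\partial^{p-1}b=0$, put $\beta=\sum_{i<r}b_ie_y^{p^i}$, and define $A(y,b)\in\fn_S$ by
\[
\nabla+A(y,b)=D_y+\sum_{j=0}^{J-1}t^{p^j-1}\beta^{p^j}.
\]
This connection commutes with $e_y$. By \eqref{eq:J},
\begin{equation}\label{eq:curv}
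\psi(A(y,b))=t^{p^J-p}\beta^{p^J}.
\end{equation}
Let $z=(y,b)$ and $z'=(y',b')$ lie in the source of $\ell$. Suppose that they are divisible by $\pi$ and congruent modulo $\pi^j$. By \eqref{eq:lin} we have $\psi_y\equiv\psi_{y'}$ modulo $\pi^{j+1}$. Also $\beta-\beta'\equiv\sum(b_i-b_i')\bar e^{p^i}$ and $\beta^p\equiv\beta'^p$ modulo $\pi^{j+1}$. Therefore
\begin{equation}\label{eq:newton}
TA(z)-TA(z')\equiv\ell(z-z')\pmod{\pi^{j+1}}.
\end{equation}
We have $A(0)=\pi A_\infty$. Successive approximation over $\Lambda=k[\pi]$ now gives $z_0=(y_0,b_0)$, divisible by $\pi$, such that
\[
TA(z_0)\equiv\pi I\pmod{\pi^{\nu+1}}.
\]

\medskip\noindent\textit{Step 5. A family of $p$-flat connections at infinity.}
Take an indeterminate $u_\mu$ for each free monomial $\mu$. Let $\Lambda$ be the perfect closure of the polynomial ring $k[\pi,(u_\mu)]$, and put
\[
(y,b)=z_0+\pi^\nu\ell^{-1}\Bigl(\sum_\mu u_\mu\mu\Bigr).
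\]
Let $\pi^c$ be the largest power of $\pi$ which divides $\Delta_{y_0}$. By Step 2 we have $c<\nu$ and $\Delta_y\equiv\Delta_{y_0}\pmod{\pi^\nu}$. So $\Delta_y=\pi^c\Delta'$, where $\Delta'$ is congruent modulo $\pi$ to a nonzero element of $k((w))$. Let $v\in k((w))$ be the inverse of that element, and put
\[
g=\bigl(1-(1-v\Delta')^\nu\bigr)^p .
\]
Then $\partial g=0$, $g\in\Delta'S$ and $g\equiv1\pmod{\pi^{\nu+1}}$.

The entries of $gb$ lie in $\pi\Delta'S$. By \eqref{eq:curv} and $f_{e_y}(e_y)=0$, we have
\[
\psi(A(y,gb))=\sum_{i<r}\eta_i^pe_y^{p^i},\qquad
\eta_i\in(\pi\Delta')^{p^{J-1}}S\subseteq(\pi^{\nu+1}\Delta_y)^{p^r}S .
\]
The inclusion holds because $p^{J-1-r}\ge2\nu\ge\nu+1+c$. By $(*)$ there is $A\in\pi\fn_S$ with $\psi(A)=0$ and $A\equiv A(y,gb)\equiv A(y,b)$ modulo $\pi^{\nu+1}$. By \eqref{eq:newton},
\[
TA=\pi I+\pi^\nu\sum_\mu f_\mu\mu,\qquad f_\mu\in\Lambda,\quad f_\mu\equiv u_\mu\pmod\pi .
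\]

\medskip\noindent\textit{Step 6. Passing to a polynomial solution.}
Write $A=A^++E$, where $A^+$ is a polynomial in $t$ and $E$ involves only negative powers of $t$. Work over $\bar\Lambda=\Lambda/(f_\mu)_\mu$. There $TA^+=\pi I$, and all exponents in $E$ are $\equiv-1\pmod p$.

Suppose that $E\equiv0\pmod{\pi^j}$, as is the case for $j=1$. By \eqref{eq:lin},
\[
\psi(A^+)\equiv-\partial^{p-1}E=t^{1-p}E\pmod{\pi^{j+1}}.
\]
The left side is a polynomial and the right side has only negative powers of $t$. So both vanish modulo $\pi^{j+1}$. By induction, all coefficients of $\psi(A^+)$ lie in $\bigcap_j\pi^j\bar\Lambda$.

Regard \eqref{eq:goal} as a finite system of polynomial equations over $k$. Its unknowns are $\pi$ and the coefficients of a polynomial of degree at most $\deg A^+$. Suppose that it has no solution in $k$ with $\pi\ne0$. By the Nullstellensatz, some power $\pi^j$ lies in the ideal of the system. Substituting $A^+$ gives $\pi^j\in\pi^{j+1}\bar\Lambda$. Thus in $\Lambda$ there is an identity
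\[
\pi^j(1-\pi\lambda)=\sum_{\mu\in\Sigma}g_\mu f_\mu
\]
with $\Sigma$ finite. Set $u_\mu=0$ for $\mu\notin\Sigma$. For a large power $q$ of $p$, this identity and the congruences $f_\mu\equiv u_\mu\pmod\pi$, $\mu\in\Sigma$, hold in the local ring of $k[\pi^{1/q},(u_\mu^{1/q})_{\mu\in\Sigma}]$ at the origin. They show that the $\#\Sigma$ elements $f_\mu$ generate an ideal primary to the maximal ideal. The ring has dimension $\#\Sigma+1$, so this contradicts Krull's height theorem.
\end{proof}

\section{Embedding problem over the affine line}\label{sec:EP}

In \S\ref{subsec:noncomm} and \S\ref{subsec:comm}, $G$ is a finite group scheme and $N\subseteq G^0$ is a minimal nontrivial normal subgroup of $G$. We are given a Nori-reduced $G/N$-torsor $P''$ over $\Spec k[x^p]$.

The Frobenius kernel of $N$ is normal in $G$, so $N$ has height one. By minimality, $\Lie N$ has no nonzero proper $G$-stable restricted subalgebra. Fix a model $(Q,D_0)$ and a basis $\xi_1,\dots,\xi_d$ of $\fn$. The cover $Q/G^0$ is the Frobenius pullback of the \'etale part of $P''$, so it is connected.

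\subsection{Non-commutative kernels}\label{subsec:noncomm}

\begin{lem}\label{lem:good}
Suppose that $N$ is not commutative. Then there is $m>pd$, prime to $p$, such that the pullback of the model by $x\mapsto x^m$ has a good triple.
\end{lem}

\begin{proof}
By minimality, $\Lie N$ has trivial center. By Lemma \ref{lem:localflat} there is a $p$-flat $D\in D_0+\fn_F$. The horizontal elements of $\fn_F$ form a restricted Lie algebra $\fn^D$ over $F^p$, and $\fn^D\otimes_{F^p}F=\fn_F$ by Cartier descent.

\medskip\noindent\textit{A horizontal point of $Z$.}
The algebra $\fn^D$ is not nilpotent, so by Engel's theorem it contains an operator $\zeta$ which is not nilpotent. On the $F^p$-span of the $\zeta^{p^i}$, the $p$th power map is $p$-linear and not nilpotent. Its fixed vectors over $(F^p)^{\sep}$ form a nonzero finite $\F_p$-vector space. The wild inertia group is a pro-$p$-group, so it fixes a nonzero vector $h$ of this space. Then $h$ is defined over $k((x^{-p/m}))$ for some $m$ prime to $p$, and we may take $m>pd$.

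Pull everything back by $x\mapsto x^m$ and keep the notation. The cover $Q/G^0$ stays connected by Lemma \ref{lem:pullback}(1). Now $h\in\fn^D$ and $h^p=h$. The operator $\ad h$ is nonzero and diagonalizable, with eigenvalues in $\F_p$. After multiplying $h$ by an element of $\F_p^\times$, we find $e\ne0$ in $\fn^D$ with $[h,e]=e$.

\medskip\noindent\textit{Conditions (a) and (b).}
The equations of $Z$, read in $\fn^D$, define a smooth $F^p$-scheme $Z^D$ with $Z^D_F=Z_F$. Choose a basis of $\fn^D$. Among the associated linear coordinates, choose \'etale coordinates $z_1,\dots,z_\delta$ of $Z^D$ at $(h,e)$. Let $K_1\subset F$ be a finitely generated extension of $K$ over which this basis and $(h,e)$ are defined.

The field $F^p$ has infinite transcendence degree over $k$. So by Hensel's lemma we can move $(h,e)$ slightly in $Z^D(F^p)$, keeping $e\ne0$, until the values of the $z_i$ are algebraically independent over $K_1$. The coordinates of $(h,e)$ in the basis $\xi_i$ then have transcendence degree at least $\delta$ over $K$. Hence $(h,e)$ lies over the generic point of a connected component $Z_1$ of $Z$. Every function on $Z$ which vanishes at $(h,e)$ therefore vanishes on $Z_1$. This gives (b).

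A point of $Q(\bar K)$ identifies $\fn_{\bar K}$ with $\Lie N\otimes\bar K$. It identifies $Z_{\bar K}$ with $\cZ_{\bar K}$, where $\cZ$ is the smooth $k$-scheme defined by the same equations in $\Lie N$. Then $(Z_1)_{\bar K}$ comes from an open and closed subscheme $\cZ_1\subseteq\cZ$, which is necessarily stable under $G^0$. It is also stable under $G(k)$. Indeed, $Z_1$ is defined over $K$, and $\mathrm{Aut}(\bar K/K)$ is transitive on $Q(\bar K)$ because $Q/G^0$ is connected.

Let $\mathfrak v\subseteq\Lie N$ be spanned by the $e'^{p^i}$ with $(h',e')\in\cZ_1(k)$ and $i\ge0$. Since $\cZ_1$ is reduced, the annihilator of $\mathfrak v$ is the intersection of the kernels of the equivariant maps $(\Lie N)^\vee\to\cO(\cZ_1)$, $\lambda\mapsto\lambda(e'^{p^i})$. So $\mathfrak v$ is $G$-stable, and in particular it is an ideal. By Jacobson's formula it is closed under $p$th powers. It is nonzero, so $\mathfrak v=\Lie N$. A $K$-linear form which kills all $e^{p^i}$ does so on all of $Z_1$, hence kills $\mathfrak v$. This gives (a).

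\medskip\noindent\textit{Condition (c).}
For $a\in F^\times$, replace the triple by $(D-(a'/a)h,\,h,\,ae)$. The new connection is $p$-flat by \eqref{eq:J}, because $(a'/a)^p+\partial^{p-1}(a'/a)=0$. It commutes with $h$ and with $ae$. Conditions (a) and (b) are unaffected, and the roots of $f_e$ are multiplied by $a$.

For each nonzero root $\lambda$, the elements $a$ with $a\lambda\in(F^{\sep})^p$ form at most one coset of $F^{\times p}$. Since $F^\times/F^{\times p}$ is infinite, some choice of $a$ gives (c).
\end{proof}

\begin{prop}\label{prop:noncomm}
If $N$ is not commutative, then $\phi^*P''$ lifts to a Nori-reduced $G$-torsor for some $\phi\in k[t]$ with $\phi'\ne0$.
\end{prop}

\begin{proof}
Take $m$ as in Lemma \ref{lem:good}, and apply Proposition \ref{prop:key} to the pulled back model and the basis $\xi_i$. Put $\phi=(t^p+st)^m$. The torsor $\phi^*P''$ is Nori-reduced by Lemma \ref{lem:pullback}(2). Since $(d-1)p\le m-2$, Lemma \ref{lem:proper} applies to $\phi^*D_0+A$.
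\end{proof}

\subsection{Commutative kernels}\label{subsec:comm}

For local $G$, commutative kernels are covered by \cite{ot19}. When $G$ is disconnected, we also need many torsors under twisted forms of $\mu_p^d$.

Let $V\to\A^1_k$ be a connected \'etale Galois cover with group $\Gamma$. Let $C$ be the Cartier operator on $\Omega(V)$, and let $\cH(V)$ be the finite group of its fixed points. For a finite $\F_p[\Gamma]$-module $W$, put $\cH(V,W)=(W\otimes\cH(V))^\Gamma$. The next lemma is in the spirit of the Deuring--Shafarevich formula and of Nakajima's equivariant form of it \cite{na85}.

\begin{lem}\label{lem:log}~
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item The map $1-C$ is surjective on $(W\otimes\Omega(V))^\Gamma$, and $\cH(V,W)$ is exact in $W$.
\item Let $W$ be simple and nontrivial. Then $\dim\cH(\phi^*V,W)$ is unbounded as $\phi$ runs through the composites of the polynomials $t^m$ and $(t^p+t)^m$, with $m>1$ prime to $p$.
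\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $C$ does not increase pole orders. So $(W\otimes\Omega(V))^\Gamma$ is a union of finite dimensional $C$-stable $k$-subspaces. On each of them $1-C$ is surjective, because $C$ is $p^{-1}$-linear and $k$ is algebraically closed. The functor $W\mapsto(W\otimes\Omega(V))^\Gamma$ is exact by Galois descent. The snake lemma gives the second assertion.

(2) After a pullback by $t^m$, Abhyankar's lemma lets us assume that an inertia group $\Gamma_\infty$ at infinity is a $p$-group. Let $R\subset\F_p[\Gamma/\Gamma_\infty]$ be the kernel of the augmentation. The residue map $\cH(V)\to R$ is surjective. Indeed, $\mathrm{Pic}^0$ of the compactification of $V$ is $p$-divisible. So a divisor of degree zero supported at infinity is congruent modulo $p$ to some $\mathrm{div}(g)$, and $dg/g$ has the required residues.

The dual $W^\vee$ has a nonzero $\Gamma_\infty$-fixed vector, so it is a quotient of $\F_p[\Gamma/\Gamma_\infty]$. Being simple and nontrivial, it is a quotient of $R$, hence of $\cH(V)$. By (1), the $\F_p[\Gamma]$-module $\cH(V)$ is injective, hence projective. The head and the socle of a projective module over a group algebra are isomorphic. Therefore $\cH(V,W)=\Hom_\Gamma(W^\vee,\cH(V))\neq0$.

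Let $V_m$ and $V'$ be the pullbacks of $V$ by $x^m$ and by $(t^p+t)^m$. They are connected by Lemma \ref{lem:pullback}, and $\cH(V,W)$ injects into $\cH(V_m,W)$. The curve $V'$ is Galois over the line with coordinate $x=t^p+t$, with group $\Gamma\times\Z/p$. We have
\[
\cH(V',W)\simeq\bigl(W\otimes\F_p[\Z/p]\otimes\cH(V')\bigr)^{\Gamma\times\Z/p}.
\]
The module $W\otimes\F_p[\Z/p]$ is a successive extension of $p$ copies of $W$. By (1) we get $\dim\cH(V',W)=p\dim\cH(V_m,W)$. Iterating proves (2).
\end{proof}

\begin{prop}\label{prop:comm}
If $N$ is commutative and $\Hom(G,\mu_p)=0$, then $\phi^*P''$ lifts to a Nori-reduced $G$-torsor for some $\phi\in k[t]$ with $\phi'\ne0$.
\end{prop}

\begin{proof}
The image of the $p$th power map of $\Lie N$ is a $G$-stable restricted subalgebra. So this map is zero or bijective, that is, $N\simeq\alpha_p^d$ or $N\simeq\mu_p^d$.

\medskip\noindent\textit{The case $N\simeq\alpha_p^d$.}
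Take $\phi=t^m$ with $m>pd$ prime to $p$, and put $\nabla=\phi^*D_0$. As $\fn$ is commutative, $(\ad\nabla)^p$ vanishes on $\phi^*\fn$. Hence the elements $\tilde\xi_i=\sum_{j<p}(-t)^j(\ad\nabla)^j\xi_i/j!$ are horizontal. They are congruent to $\xi_i$ modulo $t^m$. Put
\[
A=t^{p-1}\nabla^p+\sum_it^{(i-1)p}\tilde\xi_i .
\]
By \eqref{eq:J}, the connection $\nabla+A$ is $p$-flat. Since $A\equiv\sum t^{(i-1)p}\xi_i\pmod{t^{m-1}}$, Lemmas \ref{lem:pullback}(1) and \ref{lem:proper} apply.

\medskip\noindent\textit{The case $N\simeq\mu_p^d$.}
The automorphism group scheme of $N$ is \'etale, so $G^0$ centralizes $N$. The group $W=\{\zeta\in\Lie N:\zeta^p=\zeta\}$ is a simple module over $\F_p[\Gamma]$, where $\Gamma=G(k)$. With $V=Q/G^0$, we have $\fn=(W\otimes\cO(V))^\Gamma$. The elements of $W$, viewed as sections over $V$, are horizontal, since they are $p$th powers in a commutative Lie algebra.

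Identify $\cO(V)$ with $\Omega(V)$ by means of $dx$. Then \eqref{eq:J}, applied over $V$, gives
\[
(D_0+A)^p=D_0^p+(A-CA)^p\qquad(A\in\fn).
\]
The element $D_0^p$ is horizontal, so it is the $p$th power of an element of $\fn$. By Lemma \ref{lem:log}(1), there are exactly $\#\cH(V,W)$ admissible connections which are $p$-flat.

Suppose that one of the torsors $P_D$ reduces to a subgroup $H\ne G$. Then $HN=G$, so $H\cap N$ is normal in $G$. Hence $H$ is a complement to $N$. If $W$ is trivial, then $N=\mu_p$ is central and $G=H\times\mu_p$, contrary to the hypothesis. So in this case every $P_D$ is Nori-reduced.

Let $W$ be nontrivial. A complement $H$ contains $G_{\rm red}$, and $H^0$ is the kernel of a homomorphism $G^0\to N$. So there are only finitely many complements. Each complement $H$ arises from at most one $D$. Indeed, the reduction $\rho:Q\to H\backslash G$ is unique by Lemma \ref{lem:descent}(1). The difference of two such connections kills $\rho^*\cO(H\backslash G)$, so in each fiber it lies in $\Lie N\cap\Lie H=0$.

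By Lemmas \ref{lem:pullback} and \ref{lem:log}(2), we can choose $\phi$ so that $\phi^*P''$ is Nori-reduced and $\#\cH(\phi^*V,W)$ exceeds the number of complements. Then some lifting of $\phi^*P''$ is Nori-reduced.
\end{proof}

\subsection{Proofs of the main results}\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on the order of $G'$. If $G'=1$ there is nothing to prove. Otherwise, let $N\subseteq G'$ be a minimal nontrivial normal subgroup of $G$. We have $\Hom(G/N,\mu_p)=0$. So, by induction, the pullback of $P''$ by some polynomial with nonzero derivative lifts to a Nori-reduced $G/N$-torsor. Apply Proposition \ref{prop:noncomm} or Proposition \ref{prop:comm} to that torsor, and compose the two polynomials.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:line}]
The affine line has no nontrivial connected \'etale Galois cover of degree prime to $p$, and $H^1_{\rm fppf}(\A^1_k,\mu_p)=0$. So (a) implies (b).

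If (b) holds, Theorem \ref{thm:raynaud} gives a Nori-reduced torsor under $G/G^0=G(k)$. Then Theorem \ref{thm:main} with $G'=G^0$ gives (a).

A finite group scheme $H$ is linearly reductive if and only if $H^0$ is diagonalizable and $H(k)$ has order prime to $p$ \cite[Proposition 2.10]{aov08}. If such an $H$ is nontrivial, it surjects onto $\mu_p$ or onto a nontrivial constant group of order prime to $p$. Hence (b) and (c) are equivalent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
(1) By Riemann--Roch there is a finite map $X_0\to\A^1_k$ of degree prime to $p$. Corollary \ref{cor:line} and Lemma \ref{lem:pullback}(1) give a Nori-reduced $G$-torsor $P$ over $X_0$. A section of the finite map $P/H\to X_0$ over $U$ extends to $X_0$. So $P|_U$ is Nori-reduced as well.

(2) Put $G''=G/G'$. By (1) there is a surjection $\pi^{\N}(U)\to G''$ which factors through $\pi^{\N}(X_0)$. It therefore factors through $\varprojlim_{\mathbf r}\pi^{\N}(\sqrt[p^{\mathbf r}]{\mathbf D/X_0})$. Thus condition (ii) of Theorem \ref{thm:otabe} holds, and that theorem gives the result.
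\end{proof}

\end{document}
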